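\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\sfN}{\mathsf N}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Sym}{\operatorname{Sym}}

\title[Volume bounds and total scalar curvature]{Optimal volume upper bounds for K\"ahler manifolds with positive total scalar curvature}
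\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend the optimal volume bound for K\"ahler manifolds with positive Ricci curvature to manifolds with only an integral lower bound on the scalar curvature, or on the sum of the $p$ smallest Ricci eigenvalues. Such a manifold fibres meromorphically over a base of dimension less than $p$, and the general fibre has at most the volume of a projective space. We also prove a sharp inequality between the volume and the product of the averaged Ricci eigenvalues, and deduce that the Fubini--Study metric maximizes the total scalar curvature under a Ricci lower bound. These results come from an optimal bound for the volume of the leaves of a holomorphic foliation with positive slopes.
\end{abstract}

\maketitle

\section{Introduction}

Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$, and write $\vol(X,\omega)=\int_X\omega^n$. Normalize the Fubini--Study metric by $\vol(\PP^n,\omega_{FS})=(2\pi)^n$, so that $\Ric(\omega_{FS})=(n+1)\omega_{FS}$. The K\"ahler counterpart of Bishop's theorem states that
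\begin{equation}\label{eq:zhang}
\Ric(\omega)\geq(n+1)\omega\quad\Longrightarrow\quad\vol(X,\omega)\leq\vol(\PP^n,\omega_{FS}),
\end{equation}
with equality only for $(\PP^n,\omega_{FS})$. This is due to K. Fujita \cite{F} for K\"ahler--Einstein metrics and to K. Zhang \cite{Z} in general. Recently Li--Miao--Zhang \cite{LMZ} found the second largest volume. Lyu--Zhang \cite{LZ} proved Fujita's bound for Fano manifolds with semistable tangent bundle. Datar--Seshadri \cite{DS} obtained \eqref{eq:zhang} for a curvature condition which covers both Ricci and holomorphic sectional curvature.

No such bound can hold for the scalar curvature $S(\omega)=\tr_\omega\Ric(\omega)$, as the product of a small $\PP^1$ with a large torus shows. In Gromov's picture of scalar curvature \cite{G}, what one should expect instead is a map to a space of lower dimension whose fibres are small. The aim of this paper is to prove a statement of this kind for K\"ahler manifolds, with the optimal constant, which has \eqref{eq:zhang} as a special case.

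Let $\lambda_1\leq\dots\leq\lambda_n$ be the eigenvalues of $\Ric(\omega)$ with respect to $\omega$. They are continuous functions on $X$, and we only use their averages
$$
r_j:=\frac{1}{\vol(X,\omega)}\int_X\lambda_j\,\omega^n.
$$
In particular $r_1+\dots+r_n$ is the average scalar curvature.

\begin{theorem}\label{thm:main}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$. Suppose that, for some $p\in\{1,\dots,n\}$,
$$
r_1+\dots+r_p\geq p(n+1).
$$
Then there is a meromorphic fibration $X\dashrightarrow W$, canonically determined by $[\omega]$, such that $\dim W<p$ and the general fibre $Z\subseteq X$ is rationally connected with
\begin{equation}\label{eq:main}
\vol(Z,\omega)\leq\vol(\PP^k,\omega_{FS}),\qquad k=\dim Z.
\end{equation}
If $W$ is not a point, the right-hand side can be multiplied by $(\frac n{n+1})^k$. Equality holds in \eqref{eq:main} if and only if $(X,[\omega])\cong(\PP^n,[\omega_{FS}])$. When $p<n$, equality forces $(X,\omega)$ to be biholomorphically isometric to $(\PP^n,\omega_{FS})$.
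\end{theorem}

For $p=1$ the base is a point, and we obtain \eqref{eq:zhang} under an integral hypothesis. For $p=n$ the only hypothesis is that the average scalar curvature is at least that of $\omega_{FS}$. Then $X$ need not be projective, and the conclusion is a dichotomy: either $X$ has at most the volume of $\PP^n$, or it is fibred by subvarieties of smaller volume than the linear subspaces of the same dimension. Products of a small $\PP^{n-p+1}$ with a torus show that the bound on $\dim W$ cannot be lowered. For projective $X$, positive total scalar curvature was known to produce rational curves of bounded area \cite{MM,JLR}; see also \cite{T} for sharp systolic inequalities. These results do not bound the volume of $X$ or of the fibres of a fibration.

When $r_1>0$, every Ricci eigenvalue contributes to the volume bound, and not just the smallest one.

\begin{theorem}\label{thm:product}
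Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$ with $r_1>0$. Then
$$
r_1r_2\cdots r_n\cdot\vol(X,\omega)\leq(n+1)^n\vol(\PP^n,\omega_{FS}).
$$
Equality holds if and only if $(X,\omega)$ is biholomorphically isometric to $(\PP^n,c\,\omega_{FS})$ for some $c>0$.
\end{theorem}

One has to average before multiplying. Indeed $\int_X\lambda_1\cdots\lambda_n\,\omega^n=(2\pi)^nc_1(X)^n$, and the Fano fourfold $\PP(\cO_{\PP^3}\oplus\cO_{\PP^3}(3))$ has $c_1^4=800>5^4$.

Theorem \ref{thm:product} shows that, in the setting of \eqref{eq:zhang}, any excess of curvature has to be paid for in volume.

\begin{corollary}\label{cor:scalar}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n\geq2$ with $\Ric(\omega)\geq(n+1)\omega$. Then
\begin{equation}\label{eq:excess}
\int_X\big(S(\omega)-n(n+1)\big)\,\omega^n\leq(n+1)\big(\vol(\PP^n,\omega_{FS})-\vol(X,\omega)\big),
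\end{equation}
and the factor $n+1$ on the right is optimal. In particular,
$$
\int_XS(\omega)\,\omega^n\leq\int_{\PP^n}S(\omega_{FS})\,\omega_{FS}^n,
$$
with equality if and only if $(X,\omega)$ is biholomorphically isometric to $(\PP^n,\omega_{FS})$.
\end{corollary}

The proof of \eqref{eq:zhang} in \cite{Z} goes through the $\delta$-invariant, and needs $X$ to be Fano. We use the Harder--Narasimhan filtration of the tangent bundle instead. Its members with positive slopes are foliations, and their general leaves have rationally connected closures by \cite{BM,CP,Ou,CaoP}. The core of the paper is the following optimal quantitative form of that result. Slopes are normalized so that $\xi$ itself has slope $n$; see \eqref{eq:deg}.

\begin{theorem}\label{thm:leaves}
Let $X$ be a compact K\"ahler manifold of dimension $n$ with a K\"ahler class $\xi$. Let $\cF\subseteq T_X$ be a foliation of rank $k\geq1$ whose Harder--Narasimhan slopes $\mu_1,\dots,\mu_k$ are all positive, and let $Z$ be the closure of a general leaf. Then
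$$
\mu_1\cdots\mu_k\,(\xi^k\cdot Z)\leq
\begin{cases}
n^k&\text{if }k<n,\\
(n+1)^n&\text{if }k=n.
\end{cases}
$$
\end{theorem}

Both bounds are attained on $\PP^n$: the first by the foliation $\cO(1)^{\oplus k}$ given by a linear projection, and the second by $T_{\PP^n}$.

Our starting point is the argument of Lyu--Zhang \cite{LZ}, which has a predecessor in Ran \cite{R}. They filter a trivial bundle of sections by the order of vanishing and add up the degrees of the graded pieces. This gives Theorem \ref{thm:leaves} for rational $\xi$ when $\cF=T_X$ is semistable. The idea of playing vanishing orders along a leaf against the positivity of $\cF$ goes back to Bost \cite{B} and Bogomolov--McQuillan \cite{BM}.

Three further steps are needed here. We carry out the count along the leaves, keeping track of all the slopes. We replace $\xi$ by a normalized class, which can be approximated by line bundles even when $X$ is not projective. Finally, the Khovanskii--Teissier inequalities on the graph of the foliation control the normalization and give the constant $n^k$. The equality case of Theorem \ref{thm:main} relies on the nefness criterion proved in \cite{Z} with Newton--Okounkov bodies.

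In Section \ref{sec:pre} we collect the tools we need. Section \ref{sec:rational} contains the estimate for rational classes, and Section \ref{sec:general} proves Theorem \ref{thm:leaves}. The curvature results are deduced in Section \ref{sec:curvature}.

\section{Preliminaries}\label{sec:pre}

Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n$, and $\xi=\frac1{2\pi}[\omega]$. Thus $\vol(Z,\omega)=(2\pi)^k\,\xi^k\cdot Z$ for a subvariety $Z$ of dimension $k$. An open subset of $X$ is called \emph{big} if its complement is analytic of codimension at least two.

\subsection{Harder--Narasimhan slopes}
\hfill\\
For a torsion-free coherent sheaf $\cE$ on $X$ we put
\begin{equation}\label{eq:deg}
\deg\cE:=n\,\frac{c_1(\cE)\cdot\xi^{n-1}}{\xi^n},\qquad\mu(\cE):=\frac{\deg\cE}{\rk\cE}.
\end{equation}
With this normalization, $\deg T_X$ is the average of $S(\omega)$.

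The sheaf $\cE$ has a unique Harder--Narasimhan filtration \cite[Chapter V]{Kob}. Its \emph{Harder--Narasimhan slopes} are the slopes of the graded pieces, each repeated as many times as the rank of the piece. A subsheaf of rank $r$ has degree at most the sum of the $r$ largest of them.

Reflexive tensor products of semistable sheaves are semistable, as a consequence of \cite{BS}. Hence the same holds for symmetric powers, and we get the following.

\begin{lemma}\label{lem:sym}
Let $\cF$ be a reflexive sheaf with Harder--Narasimhan slopes $\mu=(\mu_1,\dots,\mu_k)$, and let $\cL$ be a line bundle. Then the Harder--Narasimhan slopes of $(\Sym^j\cF^*)^{**}\otimes\cL$ are the numbers
$$
\deg\cL-\mu\cdot a,\qquad a\in\NN^k,\quad a_1+\dots+a_k=j.
$$
\end{lemma}

\subsection{Ricci curvature and slopes}
\hfill\\
Let $\cF\subseteq T_X$ be a saturated subsheaf of rank $k$. It is a subbundle on a big open set $X^\circ$, and we let $\Pi$ be the orthogonal projection onto it. Since $\omega$ is K\"ahler, the mean curvature of $T_X$ is the Ricci endomorphism. So the Chern--Weil formula \cite[Chapter V]{Kob} gives
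\begin{equation}\label{eq:CW}
\deg\cF=\frac1{\vol(X,\omega)}\int_{X^\circ}\big(\tr(\Pi\circ\Ric)-|\bar\partial\Pi|^2\big)\,\omega^n\leq r_{n-k+1}+\dots+r_n.
\end{equation}

\begin{lemma}\label{lem:major}
Let $\mu_1\leq\dots\leq\mu_n$ be the Harder--Narasimhan slopes of $T_X$.
\begin{enumerate}
\item For every $p$ one has $\mu_1+\dots+\mu_p\geq r_1+\dots+r_p$, with equality for $p=n$.
\item If $r_1>0$, then $\mu_1>0$ and $\mu_1\cdots\mu_n\geq r_1\cdots r_n$. Equality holds only if $\mu_j=r_j$ for all $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p=n$, both sums equal $\deg T_X$. By \eqref{eq:CW}, the inequality in (1) holds whenever $n-p$ is the rank of a member of the Harder--Narasimhan filtration. Between two consecutive such values of $p$, the left-hand side is affine in $p$ and the right-hand side is convex. This proves (1).

If $r_1>0$, then $\mu_1\geq r_1>0$. Summation by parts gives
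$$
\sum_{j=1}^n\log\frac{r_j}{\mu_j}\leq\sum_{j=1}^n\frac{r_j-\mu_j}{\mu_j}=\sum_{p=1}^{n-1}\Big(\frac1{\mu_p}-\frac1{\mu_{p+1}}\Big)\sum_{j\leq p}(r_j-\mu_j)\leq0.
$$
The first inequality is strict unless $r_j=\mu_j$ for all $j$.
\end{proof}

\subsection{Foliations with positive slopes}\label{sec:foliation}
\hfill\\
A \emph{foliation} is a saturated subsheaf $\cF\subseteq T_X$ which is closed under the Lie bracket. A member $\cF$ of the Harder--Narasimhan filtration of $T_X$ whose slopes are all positive is a foliation. Indeed, the bracket induces an $\cO_X$-linear map $\Lambda^2\cF\to T_X/\cF$, and every slope of the source exceeds every slope of the target.

The next theorem is due to Bogomolov--McQuillan \cite{BM} and Campana--P\u aun \cite{CP} for projective manifolds, and to Ou \cite{Ou} and Cao--P\u aun \cite{CaoP} in the K\"ahler case.

\begin{theorem}\label{thm:algebraic}
Let $\cF\subseteq T_X$ be a foliation whose Harder--Narasimhan slopes are all positive. Then $\cF$ is induced by a meromorphic fibration $X\dashrightarrow W$ whose general fibre is rationally connected.
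\end{theorem}

If $\cF=T_X$, the slope condition gives $H^0(X,\Omega_X^2)=0$, so $X$ is projective and only the projective case of the theorem is needed.

Let $\cF$ be as in Theorem \ref{thm:algebraic}, of rank $k$. By flattening and resolution of singularities (see \cite[Lemma 1.3]{C}), the fibration has a model
\begin{equation}\label{eq:model}
X\xleftarrow{\ \pi\ }Y\xrightarrow{\ f\ }W
\end{equation}
with the following properties:
\begin{itemize}
\item $Y$ and $W$ are compact K\"ahler manifolds, $\pi$ is bimeromorphic, and $f$ is surjective with connected fibres;
\item every prime divisor of $Y$ whose image in $W$ has codimension at least two is $\pi$-exceptional.
\end{itemize}
If $k=n$, we take $Y=X$ and let $W$ be a point.

We denote by $W^\circ$ the set of regular values of $f$, and by $G$ a general fibre. So $G$ is a rationally connected projective manifold, which $\pi$ maps bimeromorphically onto the closure $Z$ of a leaf. We put
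$$
\eta:=\pi^*\xi,\qquad\deg c:=n\,\frac{c\cdot\eta^{n-1}}{\xi^n}\quad\text{for }c\in H^2(Y,\RR).
$$
Exceptional divisors of $\pi$ have degree zero. Hence for a line bundle $A$ on $Y$, the number $\deg c_1(A)$ is the degree of the line bundle $(\pi_*A)^{**}$ on $X$.

\section{Rational classes}\label{sec:rational}

We keep the notation of Section \ref{sec:foliation}, and let $\mu=(\mu_1,\dots,\mu_k)$ be the Harder--Narasimhan slopes of $\cF$. The goal of this section is the following estimate, in which $f_*$ denotes the Gysin map.

\begin{proposition}\label{prop:rational}
Let $L$ be an $f$-ample $\QQ$-line bundle on $Y$ such that $f_*(c_1(L)^{k+1})=0$. Then
$$
\big(\mu_1\cdots\mu_k\,(L^k\cdot G)\big)^{1/k}\leq\frac{k+1}k\,\deg c_1(L).
$$
\end{proposition}

We begin with a simple lattice point estimate.

\begin{lemma}\label{lem:count}
If $\Gamma\subset\NN^k$ has $N$ elements, then
$$
\frac1N\sum_{a\in\Gamma}\mu\cdot a\geq\frac k{k+1}\,(k!\,N\mu_1\cdots\mu_k)^{1/k}-\frac12\sum_{i=1}^k\mu_i.
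$$
\end{lemma}

\begin{proof}
The set $U=\Gamma+[0,1)^k$ has measure $N$. The mean of $\mu\cdot x$ over $U$ is $\frac1N\sum_{\Gamma}\mu\cdot a+\frac12\sum_i\mu_i$. Among subsets of $\RR^k_{\geq0}$ of measure $N$, this mean is smallest for the simplex $\{\mu\cdot x\leq t\}$ with $t^k=k!\,N\mu_1\cdots\mu_k$. There it equals $\frac k{k+1}t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rational}]
Both sides are homogeneous in $L$, so we may assume that $L$ is a line bundle. For $m\gg1$ the higher direct images of $L^m$ vanish, and $\cE_m:=f_*L^m$ is a torsion-free sheaf of rank
$$
N_m=\frac{L^k\cdot G}{k!}\,m^k+O(m^{k-1}).
$$
By the Grothendieck--Riemann--Roch theorem \cite{OTT}, $c_1(\cE_m)$ is a polynomial in $m$ of degree at most $k+1$. The coefficient of $m^{k+1}$ is $f_*(c_1(L)^{k+1})/(k+1)!=0$. So $c_1(\cE_m)=O(m^k)$.

Define reflexive sheaves on $X$ by
$$
\cV:=(\pi_*f^*\cE_m)^{**},\qquad\cL:=(\pi_*L)^{**}.
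$$
The sheaf $\cE_m$ is locally free outside an analytic set $B\subset W$ of codimension at least two. By the choice of the model \eqref{eq:model}, $\pi(f^{-1}(B))$ also has codimension at least two. So there is a big open set $X^\circ\subseteq X$, disjoint from $\pi(f^{-1}(B))$, over which $\pi$ is an isomorphism and $\cF$ is a subbundle. On $X^\circ$ the sheaf $\cV$ is the vector bundle $f^*\cE_m$. It follows that
\begin{equation}\label{eq:degV}
\deg\cV=\deg f^*c_1(\cE_m)=O(m^k),\qquad\deg\cL=\deg c_1(L).
\end{equation}

We now filter $\cV$ by the order of vanishing along the leaves. Near a point of $X^\circ$, choose coordinates $(z,w)$ in which the leaves are $\{w=\mathrm{const}\}$, a trivialization of $\cL$, and a local frame $s_1,\dots,s_{N_m}$ of $\cE_m$. Each $s_b$ is a section of $L^m$, so it gives a holomorphic function $s_b(z,w)$. For a local section $u=\sum_bh_b\otimes s_b$ of $\cV$ and $a\in\NN^k$, set
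$$
D^au:=\sum_bh_b\,\partial_z^as_b.
$$
This is $\cO_X$-linear in $u$. It is independent of the frame, because functions pulled back from $W$ are constant along the leaves.

Let $\cK_j$ be the subsheaf of $\cV|_{X^\circ}$ defined by $D^au=0$ for all $|a|<j$. By the Leibniz and chain rules, $\cK_j$ does not depend on the remaining choices. Moreover the derivatives of order $j$ define a homomorphism
\begin{equation}\label{eq:symbol}
\cK_j\longrightarrow(\Sym^j\cF^*)^{**}\otimes\cL^m
\end{equation}
on $X^\circ$, with kernel $\cK_{j+1}$. Starting from $\cK_0=\cV$, we extend the $\cK_j$ to coherent subsheaves of $\cV$ on all of $X$ by induction. Once $\cK_j$ is extended, so is the map \eqref{eq:symbol}, since its target is reflexive. We let $\cK_{j+1}$ be the kernel of the extension.

At a general point of $X$, the fibre of $\cV$ is $H^0(G,L^m)$, and the $z$ are local coordinates on the connected manifold $G$. A nonzero section cannot vanish to infinite order there, and $H^0(G,L^m)$ has finite dimension. So $\cK_j$ has rank zero for large $j$, and therefore vanishes.

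Each quotient $\cK_j/\cK_{j+1}$ is a subsheaf of the target of \eqref{eq:symbol}. By Lemma \ref{lem:sym} there is a set $\Gamma_j\subseteq\{a\in\NN^k:|a|=j\}$ with $\rk(\cK_j/\cK_{j+1})$ elements such that
$$
\deg(\cK_j/\cK_{j+1})\leq\sum_{a\in\Gamma_j}(m\deg\cL-\mu\cdot a).
$$
The union $\Gamma=\bigcup_j\Gamma_j$ has $N_m$ elements. Summing over $j$, we get
\begin{equation}\label{eq:key}
\sum_{a\in\Gamma}\mu\cdot a\leq mN_m\deg\cL-\deg\cV.
\end{equation}
Together with \eqref{eq:degV} and Lemma \ref{lem:count}, this gives
$$
\frac k{k+1}\,(k!\,N_m\,\mu_1\cdots\mu_k)^{1/k}\leq m\deg c_1(L)+O(1).
$$
Divide by $m$ and let $m\to\infty$.
\end{proof}

\section{General K\"ahler classes}\label{sec:general}

In this section we prove Theorem \ref{thm:leaves}. In general $\eta$ is not a limit of rational $(1,1)$-classes. We first show that the obstruction comes entirely from the base.

\begin{lemma}\label{lem:forms}
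One has $H^0(Y,\Omega_Y^2)=f^*H^0(W,\Omega_W^2)$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a holomorphic $2$-form on $Y$. The bundle $\Omega_Y^2|_G$ has a filtration whose graded pieces are $f^*\Omega_W^2|_G$, a sum of copies of $\Omega^1_G$, and $\Omega_G^2$. The last two have no sections, as $G$ is rationally connected \cite[IV.3.8]{Kol}. Hence $\sigma=f^*\tau$ over $W^\circ$, for a holomorphic form $\tau$ on $W^\circ$.

Let $\kappa$ be a K\"ahler form on $Y$. Then $f_*(\sigma\wedge\kappa^k)$ is a closed current of type $(2,0)$, and so a holomorphic form on $W$. On $W^\circ$ it equals $\tau\int_G\kappa^k$. Thus $\tau$ extends to $W$.
\end{proof}

For $c\in H^2(Y,\RR)$ with $c^k\cdot G\neq0$, define the \emph{normalized class}
$$
\sfN(c):=c-\frac{f^*f_*(c^{k+1})}{(k+1)\,(c^k\cdot G)}.
$$
A device of this kind is used in the projectivity criteria of Claudon--H\"oring \cite{CH}. The map $\sfN$ is continuous, and it preserves rational classes as well as classes of type $(1,1)$. For $b\in H^2(W,\RR)$, the projection formula gives
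$$
f_*\big((c+f^*b)^{k+1}\big)=f_*(c^{k+1})+(k+1)(c^k\cdot G)\,b.
$$
Therefore
\begin{equation}\label{eq:N}
\sfN(c+f^*b)=\sfN(c),\qquad f_*\big(\sfN(c)^{k+1}\big)=0.
\end{equation}

\begin{lemma}\label{lem:approx}
There are $f$-ample $\QQ$-line bundles $L_i$ on $Y$ such that $f_*(c_1(L_i)^{k+1})=0$ and $c_1(L_i)\to\sfN(\eta)$.
\end{lemma}

\begin{proof}
Note that $\eta^k\cdot G=\xi^k\cdot Z>0$, and that $\eta$ is a limit of K\"ahler classes. The classes in $H^2(Y,\RR)$ whose $(1,1)$-part is K\"ahler form an open set. So we can choose $c_i\in H^2(Y,\QQ)$ converging to $\eta$ such that each $c_i^{1,1}$ is K\"ahler.

By Lemma \ref{lem:forms}, $c_i-c_i^{1,1}$ lies in $f^*H^2(W,\RR)$. Then \eqref{eq:N} gives $\sfN(c_i)=\sfN(c_i^{1,1})$. The left-hand side is rational and the right-hand side has type $(1,1)$. So this class is $c_1(L_i)$ for a $\QQ$-line bundle $L_i$.

It differs from a K\"ahler class by the pullback of a real $(1,1)$-class on $W$. Hence $L_i$ has a metric of positive curvature over any small ball in $W$, and it is $f$-ample. The other two assertions follow from \eqref{eq:N} and the continuity of $\sfN$.
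\end{proof}

It remains to estimate the degree of $\sfN(\eta)$. Mere positivity of $f_*(\eta^{k+1})$ would give $\deg\sfN(\eta)\leq n$, and so lose a factor $(1+\frac1k)^k$ in Theorem \ref{thm:leaves}. The next lemma recovers this factor.

\begin{lemma}\label{lem:KT}
If $k<n$, then
$$
\eta^{n-1}\cdot f^*f_*(\eta^{k+1})\geq(\eta^k\cdot G)\,\eta^n.
$$
\end{lemma}

\begin{proof}
Let $\theta=\frac1{2\pi}\pi^*\omega$, a smooth semipositive form in the class $\eta$. Then $\Theta:=f_*(\theta^{k+1})$ is a closed positive $(1,1)$-current on $W$, which is smooth on $W^\circ$. Since $f$ is surjective, we can pull back its local potentials. This gives a closed positive current $f^*\Theta$ in the class $f^*f_*(\eta^{k+1})$. Writing $Y^\circ=f^{-1}(W^\circ)$, we get
\begin{equation}\label{eq:mass}
\eta^{n-1}\cdot f^*f_*(\eta^{k+1})\geq\int_{Y^\circ}f^*\Theta\wedge\theta^{n-1}.
\end{equation}

The fibre product $R^\circ=Y^\circ\times_{W^\circ}Y^\circ$ is a connected manifold of dimension $n+k$. Its closure in $Y\times Y$ is an irreducible subvariety. Let $R$ be a K\"ahler resolution of this closure, and let $\theta_1,\theta_2$ be the pullbacks of $\theta$ to $R$ by the two projections. Put
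$$
I_j:=\int_R\theta_1^j\wedge\theta_2^{n+k-j}.
$$
Integrating first along the fibres of the second projection $R^\circ\to Y^\circ$, we find
$$
I_k=(\eta^k\cdot G)\,\eta^n,\qquad I_{k+1}=\int_{Y^\circ}f^*\Theta\wedge\theta^{n-1}.
$$
Exchanging the two factors shows that $I_n=I_k$.

By the Khovanskii--Teissier inequalities \cite[\S5]{D}, the mixed intersection numbers of two K\"ahler classes form a log-concave sequence. The classes of $\theta_1$ and $\theta_2$ are limits of K\"ahler classes. Since $k<k+1\leq n$, we obtain
$$
I_{k+1}\geq I_k^{1-\frac1{n-k}}\,I_n^{\frac1{n-k}}=I_k.
$$
Combining this with \eqref{eq:mass} proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leaves}]
Apply Proposition \ref{prop:rational} to the $L_i$ of Lemma \ref{lem:approx}, and let $i\to\infty$. As $\sfN(\eta)$ and $\eta$ agree on $G$, this gives
$$
\big(\mu_1\cdots\mu_k\,(\xi^k\cdot Z)\big)^{1/k}\leq\frac{k+1}k\,\deg\sfN(\eta).
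$$
If $k=n$, then $\sfN(\eta)=\eta$ has degree $n$, and the right-hand side is $n+1$. If $k<n$, then Lemma \ref{lem:KT} gives
$$
\deg\sfN(\eta)\leq n-\frac n{k+1}=\frac{nk}{k+1},
$$
and the right-hand side is at most $n$.
\end{proof}

Next we treat the case of equality that is needed for Theorem \ref{thm:main}. We use three known results about a projective manifold $X$ of dimension $n$ with an ample class $\xi\in N^1(X)_\RR$. Here $\sigma:\hat X\to X$ is the blow-up of a point $x$, and $E$ is the exceptional divisor.
\begin{enumerate}
\item[(a)] \cite[Lemma 4.5 and Proposition 4.6]{Z}: One has $\vol(\sigma^*\xi-tE)\geq\xi^n-t^n$ for all $t\geq0$. If equality holds on $[0,a]$, where $0<a\leq(\xi^n)^{1/n}$, then $\sigma^*\xi-aE$ is nef.
\item[(b)] \cite{JLR}: If $B$ is an irreducible curve with $K_X\cdot B<0$, then every point of $B$ lies on a rational curve $C$ with $\xi\cdot C\leq(n+1)\frac{\xi\cdot B}{-K_X\cdot B}$.
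\item[(c)] \cite[Theorem 1.7]{BSz}: If $X$ is Fano and $\sigma^*(-K_X)-(n+1)E$ is nef for some $x$, then $X\cong\PP^n$.
\end{enumerate}

\begin{proposition}\label{prop:equality}
Suppose that $\xi^n=1$ and that $T_X$ is semistable of slope $n+1$. Then $X\cong\PP^n$ and $\xi=c_1(\cO_{\PP^n}(1))$.
\end{proposition}

\begin{proof}
The manifold $X$ is projective and rationally connected, so the case $n=1$ is clear. Assume $n\geq2$. Since $H^0(X,\Omega_X^2)=0$, the class $\xi$ is an ample class in $N^1(X)_\RR$.

Let $L$ be an ample line bundle, and consider \eqref{eq:key} with $\cF=T_X$. Here $\cV$ is trivial, and the rank of $\cK_j$ is $h^0(X,L^m\otimes\mathfrak m_x^j)$ for general $x$. So, as in \cite{LZ},
$$
(n+1)\sum_{j\geq1}h^0(X,L^m\otimes\mathfrak m_x^j)\leq m\,h^0(X,L^m)\deg L.
$$
Take $x$ very general, so that this holds for every ample $L$ and all large $m$. Letting $m\to\infty$ and using Fatou's lemma, we get
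$$
\int_0^\infty\vol(\sigma^*L-tE)\,dt\leq\frac{L^n\deg L}{n+1}.
$$
By homogeneity this holds for ample $\QQ$-line bundles. Letting $L\to\xi$, the continuity of the volume and Fatou's lemma give
$$
\int_0^\infty\vol(\sigma^*\xi-tE)\,dt\leq\frac n{n+1}=\int_0^1(1-t^n)\,dt.
$$
By (a), the class $\sigma^*\xi-E$ is nef. In particular $\xi\cdot C\geq1$ for every curve $C$ through a very general point.

We claim that $A:=K_X+(n+1)\xi$ is pseudoeffective. Otherwise, by \cite{BDPP}, there is a covering family of irreducible curves $B$ with $A\cdot B<0$. Apply (b) to a member through a very general point. It gives a curve $C$ through that point with $\xi\cdot C<1$, a contradiction.

On the other hand, $A\cdot\xi^{n-1}=0$ because $\mu(T_X)=n+1$. A pseudoeffective class with this property vanishes, so $c_1(X)=(n+1)\xi$. Hence $X$ is Fano and $\sigma^*(-K_X)-(n+1)E$ is nef. We conclude by (c).
\end{proof}

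\section{Curvature and volume}\label{sec:curvature}

In this section $\mu_1\leq\dots\leq\mu_n$ are the Harder--Narasimhan slopes of $T_X$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{lem:major}(1),
$$
\mu_p\geq\frac{\mu_1+\dots+\mu_p}p\geq n+1.
$$
Let $\cF$ be the largest member of the Harder--Narasimhan filtration of $T_X$ whose slopes are all at least $n+1$. It depends only on $[\omega]$, and its rank $k$ is at least $n-p+1$. By Section \ref{sec:foliation}, it is a foliation induced by a meromorphic fibration with rationally connected general fibre $Z$. The base has dimension $n-k<p$. Theorem \ref{thm:leaves} gives
$$
\xi^k\cdot Z\leq\Big(\frac n{n+1}\Big)^k\quad\text{if }k<n,\qquad\qquad\xi^n\leq1\quad\text{if }k=n.
$$
These are the asserted volume bounds.

Suppose that equality holds in \eqref{eq:main}. Then $k=n$ and $\xi^n=1$, and Theorem \ref{thm:leaves} forces $\mu_j=n+1$ for all $j$. By Proposition \ref{prop:equality}, $(X,[\omega])\cong(\PP^n,[\omega_{FS}])$. Conversely, $T_{\PP^n}$ is stable of slope $n+1$ for this class, so $Z=\PP^n$ and equality holds.

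Finally, suppose that equality holds and $p<n$. Then $r_1+\dots+r_n=n(n+1)$, so the hypothesis forces $r_1=r_n=n+1$. Hence $\lambda_1=\lambda_n$ everywhere. As $n\geq2$, Schur's lemma gives $\Ric(\omega)=(n+1)\omega$. The rigidity in \eqref{eq:zhang} shows that $\omega$ is a Fubini--Study metric.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:product}]
By Lemma \ref{lem:major}(2), all the $\mu_j$ are positive. Theorem \ref{thm:leaves} with $\cF=T_X$ then gives
\begin{equation}\label{eq:product}
r_1\cdots r_n\,\xi^n\leq\mu_1\cdots\mu_n\,\xi^n\leq(n+1)^n.
\end{equation}
This is the asserted inequality, and it also holds for $n=1$. Multiples of $\omega_{FS}$ give equality.

Suppose that equality holds in \eqref{eq:product}. Then $\mu_j=r_j$ for all $j$. We claim that $T_X$ is semistable. If not, let $\cF$ be its maximal destabilizing subsheaf, of rank $k$ with $0<k<n$. Equality holds for $\cF$ in \eqref{eq:CW}, so
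$$
\bar\partial\Pi=0,\qquad\tr(\Pi\circ\Ric)=\lambda_{n-k+1}+\dots+\lambda_n
$$
on a big open set. Thus $\Pi$ extends to a holomorphic self-adjoint endomorphism of $T_X$, and such an endomorphism is parallel.

The manifold $X$ is rationally connected, and hence simply connected. By the de Rham theorem it is a K\"ahler product $X'\times X''$, with $X'$ tangent to $\cF$. At every point, the Ricci eigenvalues of $X'$ are the $k$ largest ones of $X$, and those of $X''$ are the remaining ones. Applying \eqref{eq:product} to both factors, we get
$$
(n+1)^n\leq\binom nk(k+1)^k(n-k+1)^{n-k}.
$$
In terms of $v_j:=(j+1)^j/j!$, this says that $v_n/v_{n-k}\leq v_k/v_0$. That is false, because $v_j/v_{j-1}=(1+\frac1j)^j$ is strictly increasing. The claim follows.

Hence $r_1=r_n$, and $\omega$ is K\"ahler--Einstein by Schur's lemma. After rescaling, we are in the equality case of \eqref{eq:zhang}.
\end{proof}

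\begin{proof}[Proof of Corollary \ref{cor:scalar}]
Put $m_j=r_j/(n+1)\geq1$. By \eqref{eq:product},
$$
1+\sum_{j=1}^n(m_j-1)\leq m_1\cdots m_n\leq\frac{(2\pi)^n}{\vol(X,\omega)}.
$$
Multiplying by $(n+1)\vol(X,\omega)$ gives \eqref{eq:excess}. For $\omega=t\,\omega_{FS}$ with $0<t<1$, the ratio of the two sides of \eqref{eq:excess} is $nt^{n-1}(1-t)/(1-t^n)$. This tends to $1$ as $t\to1$, so the factor $n+1$ is optimal.

Inequality \eqref{eq:excess} can be rewritten as
\begin{equation}\label{eq:total}
\int_XS(\omega)\,\omega^n\leq(n+1)\big((2\pi)^n+(n-1)\vol(X,\omega)\big).
\end{equation}
By \eqref{eq:zhang}, the right-hand side is at most $n(n+1)(2\pi)^n$, which is the total scalar curvature of $\omega_{FS}$. Equality requires $\vol(X,\omega)=(2\pi)^n$, and then $(X,\omega)$ is $(\PP^n,\omega_{FS})$.
\end{proof}

\begin{remark}
If $\Ric(\omega)\geq(n+1)\omega$ and $X\not\cong\PP^n$, then $\vol(X,\omega)\leq\frac{2n^n}{(n+1)^n}(2\pi)^n$ by \cite{LMZ}. So \eqref{eq:total} yields an explicit gap for the total scalar curvature. We do not claim that this gap is optimal. The same applies to the factor $(\frac n{n+1})^k$ in Theorem \ref{thm:main}.
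\end{remark}

\begin{remark}
Let $X$ be any Fano manifold, and apply Theorem \ref{thm:main} with $p=n$ and $\xi=c_1(X)/(n+1)$. Then either $(-K_X)^n\leq(n+1)^n$, or $X$ has a rational fibration whose general fibre $Z$, of dimension $0<k<n$, satisfies $(-K_X)^k\cdot Z\leq n^k$. Our argument does not decide whether the first alternative always holds when $X$ has Picard number one.
\end{remark}

\end{document}
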